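\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
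\newcommand{\vphi}{\varphi}
\newcommand{\actson}{\curvearrowright}
\newcommand{\sd}{\mathbin{\vartriangle}}

\begin{document}

\begin{center}
{\LARGE\bf Ergodicity and associated flows\\[0.5ex] of nonsingular Bernoulli actions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $G$ be a countable amenable group that is not locally finite. We prove that the associated flows of the ergodic nonsingular Bernoulli actions of $G$ are exactly the Poisson flows, and that a finite base space only allows the Krieger types II$_1$ and III$_1$. Both results are new for $G=\Z$. We also prove that a conservative Bernoulli action of any infinite amenable group is weakly mixing, with no assumption on the marginals. For nonamenable groups, the same holds when the logarithmic densities of the marginals are pointwise bounded, and can fail otherwise.
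\end{abstract}

\section{Introduction}

Let $G$ be a countably infinite group and let $(\mu_h)_{h\in G}$ be equivalent probability measures on a standard Borel space $X_0$. Kakutani's theorem shows that the Bernoulli action
\begin{equation}\label{eq.action}
G\actson (X,\mu)=\prod_{h\in G}(X_0,\mu_h) : (g\cdot x)_h=x_{g^{-1}h}
\end{equation}
preserves the measure class of $\mu$ precisely when
\begin{equation}\label{eq.R}
R(g):=\sum_{h\in G}H^2(\mu_{gh},\mu_h)<+\infty\quad\text{for all } g\in G ,
\end{equation}
where $H$ is the Hellinger distance. In all statements below, $\mu$ is assumed to have no atoms, so that the action is essentially free.

Hamachi \cite{Ham81} found the first Bernoulli shift of type III, and Kosloff \cite{Kos09} the first of type III$_1$. A general theory was developed in \cite{VW17,Kos18,Dan18,BKV19}. Berendschot and Vaes \cite[Theorem A]{BV20} then showed that each of the types II$_1$, II$_\infty$ and III$_\lambda$, $0\le\lambda\le1$, occurs for each infinite amenable group. The cases $0<\lambda\le 1$ were obtained independently in \cite{KS20}.

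In type III$_0$, the orbit equivalence class of an action of an amenable group is described by Krieger's associated flow. The complete form of the realization problem is therefore to determine which flows occur. The best results so far are in \cite{BV21}. There, a \emph{Poisson flow} is defined as the tail boundary flow of a random walk on $\R$ whose steps have compound Poisson distributions (see Section \ref{sec.tail}). It is shown that every Poisson flow occurs for every infinite amenable group, and that for $G=\Z$, every flow that occurs is infinitely divisible. The gap between these two conditions was left open. Our main result identifies the class of flows that occur.

\begin{letterthm}\label{thmA}
Let $G$ be a countable amenable group that is not locally finite. An ergodic flow is the associated flow of an ergodic nonsingular Bernoulli action of $G$ if and only if it is a Poisson flow.
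\end{letterthm}

The implication ``if'' is \cite[Theorem B]{BV21}, and we prove the converse. In particular, all these groups have the same Bernoulli actions up to orbit equivalence, as far as ergodic actions are concerned. Theorem \ref{thmA} does not decide whether every infinitely divisible flow is a Poisson flow, and we do not know whether it extends to locally finite groups.

Theorem \ref{thmA} puts no restriction on the marginals, so we first need an ergodicity theorem of the same generality. This one does cover locally finite groups.

\begin{letterthm}\label{thmB}
Let $G$ be an infinite amenable group and let $G\actson(X,\mu)$ be a nonsingular Bernoulli action that is not dissipative. Its conservative part equals $C_0^G$, up to measure zero, for a Borel set $C_0\subset X_0$, and $G\actson C_0^G$ is weakly mixing. In particular, every conservative Bernoulli action of $G$ is weakly mixing.
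\end{letterthm}

Theorem \ref{thmB} was known for $G=\Z$ \cite[Theorem A]{BV21}, and for abelian $G$ with $X_0=\{0,1\}$ \cite[Theorem A]{BKV19}. For general amenable groups, it was proven in \cite[Theorem 4.1]{BV20}, following \cite{Kos18,Dan18}, under the hypothesis
\begin{equation}\label{eq.bounded}
\sup_{h\in G}\Bigl|\log\frac{d\mu_h}{d\mu_e}(u)\Bigr|<+\infty\quad\text{for a.e.\ } u\in X_0 .
\end{equation}
For abelian groups, \cite{BKV19} avoids \eqref{eq.bounded} by using that the right shift is nonsingular as well. By the recent work \cite{AK26}, this can fail for weakly mixing Bernoulli actions of any amenable group that has an infinite conjugacy class.

For $G=\Z$ and $X_0=\{0,1\}$, the type of a conservative Bernoulli shift was determined in \cite[Theorem B]{BKV19}, except when $\mu_n(0)$ tends to $0$ or $1$. In that case the action is of type III$_\lambda$, and the possible values of $\lambda\in[0,1]$ were left open. By \cite[Theorem E]{BV20}, the value $\lambda=1$ occurs. We show that it is the only one.

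\begin{letterthm}\label{thmC}
Let $G$ be a countable amenable group that is not locally finite, and let $G\actson(X,\mu)$ be a conservative nonsingular Bernoulli action with finite base space $X_0$. Either $\mu\sim\nu^G$ for a probability measure $\nu$ on $X_0$, so that the action is of type II$_1$, or the action is of stable type III$_1$.
\end{letterthm}

Locally finite groups must be excluded here: by \cite{BKV19}, they admit all types with $X_0=\{0,1\}$.

For nonamenable groups, \cite[Theorem C]{BV20} gives weak mixing and the possible types under \eqref{eq.bounded} and a growth condition that implies strong conservativeness. We replace the growth condition by the one that is obviously necessary.

\begin{letterthm}\label{thmD}
Let $G$ be a nonamenable group and let $G\actson(X,\mu)$ be a nonsingular Bernoulli action that satisfies \eqref{eq.bounded} and is not dissipative. Then the action is weakly mixing. Either $\mu\sim\nu^G$ for a probability measure $\nu$ on $X_0$, or the action is of type III$_\lambda$ with $0<\lambda\le1$.
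\end{letterthm}

Example \ref{ex.free} is a conservative Bernoulli action of a free group that is not ergodic. So neither amenability in Theorem \ref{thmB} nor \eqref{eq.bounded} in Theorem \ref{thmD} can be omitted.

We end with an outline of the proofs. As in \cite{Kos18,Dan18,BKV19,BV20,BV21}, we compare $G$ with the group $\cS_G$ of finite permutations of the coordinates. The new tool for Theorem \ref{thmB} is Proposition \ref{prop.right}: on an amenable group, Kakutani's condition for the right shift always holds after inserting the weights $e^{-R(g)}$. In Section \ref{sec.structure}, we show that if the associated flow is nontrivial, the logarithmic densities of the marginals can be rounded so that they only change by jumps. This turns the $\ell^2$-condition \eqref{eq.R} into an $\ell^1$-condition. Together with conservativeness, it yields a random walk whose step distributions are all dominated by one finite measure. In Section \ref{sec.poisson}, we approximate that walk by a compound Poisson walk. Theorem \ref{thmD} is proven in Section \ref{sec.nonamenable}, with two step ergodic averages that work for all countable groups.

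\section{Preliminaries}

\subsection{Bernoulli actions and associated flows}

Fix strictly positive Borel densities $f_h=d\mu_h/d\mu_e$, with $f_e=1$. Then $2H^2(\mu_h,\mu_k)=\|\sqrt{f_h}-\sqrt{f_k}\|_2^2$, with the norm of $L^2(X_0,\mu_e)$. We write $\|\cdot\|$ for the total variation norm of measures, so that $2H^2(\nu,\nu')\le\|\nu-\nu'\|\le 2\sqrt2\,H(\nu,\nu')$. The function $\sqrt R$ on $G$ is symmetric and subadditive.

Any permutation $\si$ of $G$ with $\sum_hH^2(\mu_{\si(h)},\mu_h)<+\infty$ acts nonsingularly by $(\si\cdot x)_h=x_{\si^{-1}(h)}$, with Radon--Nikodym cocycle
$$\om(\si,x)=\frac{d(\si^{-1}\mu)}{d\mu}(x)=\prod_{h\in G}\frac{f_{\si(h)}(x_h)}{f_h(x_h)} .$$
This covers the elements of $G$ and of $\cS_G$. The Maharam extension is the action on $X\times\R$ given by $\si\cdot(x,t)=(\si\cdot x,t+\log\om(\si,x))$.

Let $\Gamma$ be $G$ or $\cS_G$, and assume that it acts ergodically on $X$. The associated flow is the translation action of $\R$ on $L^\infty(X\times\R)^\Gamma$. We realize it by a continuous flow on a compact metric space $(Z,d)$. Being $\R$-equivariant, the factor map $X\times\R\to Z$ has the form $(x,t)\mapsto t\cdot\pi(x)$, where
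\begin{equation}\label{eq.pi}
\pi(\si\cdot x)=(-\log\om(\si,x))\cdot\pi(x)\quad\text{for all $\si\in\Gamma$ and a.e.\ $x\in X$.}
\end{equation}
By ergodicity, the stabilizer of $\pi(x)$ is a.e.\ equal to the kernel $\Lambda\subset\R$ of the flow. Type III$_1$ means that $\Lambda=\R$, and type III$_\lambda$ with $0<\lambda<1$ means that $\Lambda=\Z\log\lambda$.

We call $G\actson X$ weakly mixing if $G\actson X\times Y$ is ergodic for every ergodic probability measure preserving (pmp) action $G\actson(Y,\eta)$. It is of stable type III$_1$ if moreover all these products are of type III$_1$.

\subsection{The conservative part}

The conservative part of \eqref{eq.action} is the $G$-invariant set
$$\cC=\Bigl\{x\in X\Bigm|\sum_{g\in G}\om(g,x)=+\infty\Bigr\} .$$
The action is dissipative if $\mu(\cC)=0$ and conservative if $\mu(\cC)=1$. As $\mu$ has no atoms, ergodic actions are conservative. We use the following variant of \cite[Proposition 4.1]{VW17}.

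\begin{lemma}\label{lem.diss}
Let $L\subset G$ be finite and let $V_g\subset X_0^L$ be Borel sets satisfying
$$\sum_{g\in G}e^{-R(g)}\int_{V_g}\prod_{a\in L}f_{ga}(u_a)^{1/2}\,d\mu_e^L(u)<+\infty .$$
Then $\sum_g1_{V_g}(x_L)\,\om(g,x)<+\infty$ for a.e.\ $x$. In particular, the action is dissipative if $\sum_ge^{-R(g)}<+\infty$.
\end{lemma}
\begin{proof}
The integral of $\om(g,x)^{1/2}$ over the coordinates outside $L$ is
$$\prod_{a\in L}\Bigl(\frac{f_{ga}(x_a)}{f_a(x_a)}\Bigr)^{1/2}\;\prod_{h\notin L}\bigl(1-H^2(\mu_{gh},\mu_h)\bigr),$$
and the second product is at most $e^{|L|-R(g)}$. So $\sum_g1_{V_g}(x_L)\,\om(g,x)^{1/2}$ is finite a.e., and then so is the sum of the squares. For the last statement, take $L=\emptyset$.
\end{proof}

Let $G$ act nonsingularly on a finite measure space $(\Om,m)$, with a Radon--Nikodym cocycle $w$ satisfying $\sum_gw(g,z)=+\infty$ a.e. For every measurable $\phi\ge0$, we then have the recurrence property
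\begin{equation}\label{eq.rec}
\sum_{g\in G}\phi(g^{-1}\cdot z)\in\{0,+\infty\}\quad\text{for a.e.\ } z\in\Om .
\end{equation}
Indeed, on the invariant set where this sum is at most $k$, its integral is finite and equals the integral of $\phi\sum_gw(g,\cdot)$.

From now on, given a pmp action $G\actson(Y,\eta)$, we write
$$\Om=\cC\times\R\times Y,\qquad dm=d\mu\times\frac{dt}{1+t^2}\times d\eta,\qquad z=(x,t,y).$$
The group $G$ acts on $\Om$ by the product of the Maharam extension and $G\actson Y$. The Radon--Nikodym cocycle is
\begin{equation}\label{eq.w}
w(g,z)=\om(g,x)\,\frac{1+t^2}{1+(t+\log\om(g,x))^2}\le(1+t^2)\,\om(g,x).
\end{equation}
We let $\cS_G$ act trivially on $Y$ and use the same formula for $w(\si,z)$. For $E\subset G$, put $w(E,z)=\sum_{g\in E}w(g,z)$. Note that $t\mapsto\log(1+t^2)$ is $1$-Lipschitz. The next lemma is a form of Maharam's recurrence theorem \cite{Mah64}.

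\begin{lemma}\label{lem.maharam}
We have $w(G,z)=+\infty$ for a.e.\ $z\in\Om$.
\end{lemma}
\begin{proof}
Let $\cC_0$ be the invariant set of those $x\in\cC$ for which $\om(g,x)\to0$ as $g\to\infty$. Put $W=\{x\in\cC_0\mid\om(g,x)\le1\text{ for all }g\}$. For $x\in\cC_0$, we have $g\cdot x\in W$ if and only if $g$ maximizes $\om(\cdot,x)$, which happens for a nonempty finite set of $g$. By \eqref{eq.rec} for $G\actson\cC$, the set $\cC_0$ is null. For $x\in\cC\setminus\cC_0$, formula \eqref{eq.w} shows that $w(g,z)$ does not tend to zero.
\end{proof}

\subsection{Tail boundary flows and Poisson flows}\label{sec.tail}

Let $(\zeta_n)_{n\ge1}$ be probability measures on $\R$. Consider the random walk with independent steps of law $\zeta_n$, whose initial distribution is equivalent to the Lebesgue measure. The translation action of $\R$ on its tail $\si$-algebra is the \emph{tail boundary flow} of $(\zeta_n)$, see \cite{CW88}. Bounded tail functions correspond to uniformly bounded sequences $F_n\in L^\infty(\R)$ with $F_{n-1}(t)=\int F_n(t+s)\,d\zeta_n(s)$. Hence the flow is unchanged if we translate the $\zeta_n$, or replace finite blocks of consecutive measures by their convolution products. It is also unchanged if we pass to probability measures $\zeta_n'$ with $\sum_n\|\zeta_n-\zeta_n'\|<+\infty$, see \cite[Lemma 2.5]{CW88} and \cite[Lemma 3.1]{BV21}.

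The compound Poisson distribution of a finite positive measure $\beta$ on $\R$ is
$$\cE(\beta)=e^{-\|\beta\|}\sum_{k=0}^\infty\frac{\beta^{*k}}{k!} .$$
A \emph{Poisson flow} is the tail boundary flow of a sequence $(\cE(\beta_n))_{n\ge1}$. The trivial flow is an example: take all $\beta_n$ equal to a Gaussian measure and apply the Choquet--Deny theorem.

We need two results of \cite{BV20} on the permutation action, which is ergodic under \eqref{eq.bounded} by \cite[Proposition 3.1]{BV20}. The first is \cite[Lemma 3.2, point 3]{BV20}. The second is the statement established in the first part of the proof of \cite[Theorem 4.2]{BV20}, where no recurrence hypothesis is used.

\begin{proposition}[\cite{BV20}]\label{prop.BV}
Let \eqref{eq.action} be nonsingular and assume \eqref{eq.bounded}.
\begin{enumerate}
\item Let $\nu\sim\mu_e$ be a probability measure such that $d\mu_h/d\nu\to1$ a.e.\ as $h\to\infty$. For any enumeration of $G$, the associated flow of $\cS_G\actson X$ is the tail boundary flow of the measures $(-\log d\mu_h/d\nu)_*\mu_h$.
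\item If $G$ is nonamenable, then either $\mu\sim\nu^G$ for some probability measure $\nu$, or the associated flow of $\cS_G\actson X$ has a nonzero kernel.
\end{enumerate}
\end{proposition}

\section{Ergodicity of Bernoulli actions of amenable groups}

Throughout this section, $G$ is an infinite amenable group and \eqref{eq.action} is nonsingular. We deduce Theorem \ref{thmB} from the following result.

\begin{theorem}\label{thm.hopf}
Assume that $\mu(\cC)>0$.
\begin{enumerate}
\item The set $\cC$ is $\cS_G$-invariant. For every pmp action $G\actson(Y,\eta)$, every $G$-invariant $F\in L^\infty(\cC\times\R\times Y)$ is $\cS_G$-invariant.
\item Up to measure zero, $\cC=C_0^G$ for a Borel set $C_0\subset X_0$, and $\cS_G\actson\cC$ is ergodic.
\end{enumerate}
\end{theorem}

We start with the substitute for nonsingularity of the right shift. Its proof uses projections of small trace in the group von Neumann algebra $(L(G),\tau)$, in the spirit of \cite{PT11}.

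\begin{proposition}\label{prop.right}
For all $a\in G$ and $r\ge R(a)$, we have
$$\sum_{g\,:\,R(g)\le r}H^2(\mu_{ga},\mu_g)\le400\,r .$$
Consequently,
\begin{equation}\label{eq.right}
\sum_{g\in G}e^{-R(g)}H^2(\mu_{ga},\mu_{gb})<+\infty\quad\text{for all } a,b\in G .
\end{equation}
\end{proposition}
\begin{proof}
Put $\cH=L^2(X_0,\mu_e)$, and $(\lambda_g\xi)(h)=\xi(g^{-1}h)$ for $\xi:G\to\cH$. If $c_g=\lambda_g\xi-\xi$, then
$$\xi(ga)-\xi(g)=c_{g^{-1}}(a)+c_{a^{-1}}(e)-c_{g^{-1}}(e).$$
For $\xi(h)=(f_h/2)^{1/2}$, we have $\|c_g\|^2=R(g)$. It thus suffices to prove, for every $1$-cocycle $c:G\to\ell^2(G,\cH)$ and every nonempty finite $B\subset G$, that
\begin{equation}\label{eq.cocycle}
\Bigl(\sum_{g\in B}\|c_{g^{-1}}(a)+c_{a^{-1}}(e)-c_{g^{-1}}(e)\|^2\Bigr)^{1/2}\le20\rho,\quad\text{where }\rho=\max_{g\in B\cup\{a\}}\|c_g\| .
\end{equation}
The first reduced $\ell^2$-cohomology of an amenable group vanishes \cite{CG86}: every $1$-cocycle with values in $\ell^2(G)$ is a pointwise limit of coboundaries. Projecting onto finite dimensional subspaces of $\cH$, the same follows for $\ell^2(G,\cH)$. Both sides of \eqref{eq.cocycle} are continuous under pointwise convergence. So we may assume that $c_g=\lambda_g\xi-\xi$ with $\xi\in\ell^2(G,\cH)$.

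Consider the self-adjoint contraction $T=(2|B|)^{-1}\sum_{g\in B}(\lambda_g+\lambda_g^*)$ in $L(G)$, and its spectral projection $P=1_{[1/2,1]}(T)$. Then $\tau(P)\le4\tau(T^2)\le4/|B|$. Write $\xi_1=P\xi$ and $\xi_0=\xi-\xi_1$. Since $1-P\le2(1-T)$,
$$\|\xi_0\|^2\le2\langle(1-T)\xi,\xi\rangle=\frac1{|B|}\sum_{g\in B}\|c_g\|^2\le\rho^2 .$$
So the $\ell^2$-norm of $g\mapsto\xi_0(ga)-\xi_0(g)$ is at most $2\rho$.

Take $g\in B\cup\{a\}$. The vector $(\lambda_g^*-1)\xi_1$ has norm at most $3\rho$. It is fixed by the range projection $Q\in L(G)$ of $(\lambda_g^*-1)P$. For all $h\in G$, we have $\|Q\delta_h\|^2=\tau(Q)\le\tau(P)$. Therefore,
$$\|\xi_1(gh)-\xi_1(h)\|\le6\rho\,|B|^{-1/2}\quad\text{for all } g\in B\cup\{a\},\ h\in G .$$
Moving from $ga$ to $a$, then to $e$ and then to $g$, we get $\|\xi_1(ga)-\xi_1(g)\|\le18\rho\,|B|^{-1/2}$ for $g\in B$. This proves \eqref{eq.cocycle}. To obtain \eqref{eq.right}, use the triangle inequality and group the terms by the integer part of $R(g)$.
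\end{proof}

Assume that $\mu(\cC)>0$, and fix a pmp action $G\actson(Y,\eta)$ and a left F{\o}lner sequence $\cF_n\subset G$. We use the averages of \cite[Section 4]{BKV19}. For $z\in\Om$ and $c\in G$, let $p_{n,c}(\cdot,z)$ be the probability measure on $\cF_nc^{-1}$ that is proportional to $w(\cdot,z)$. Put
$$p_n(\cdot,z)=\frac1{|\cF_n|}\sum_{c\in\cF_n}p_{n,c}(\cdot,z)\quad\text{and}\quad(\Phi_n\phi)(z)=\sum_{g\in G}p_n(g,z)\,\phi(g\cdot z).$$
We need three properties.
\begin{itemize}
\item[(a)] The unital positive map $\Phi_n$ preserves the integral w.r.t.\ $m$. Indeed, substituting $c\cdot z$ for $z$ in the term with index $c$, we get
$$\int\Phi_n\phi\,dm=\frac1{|\cF_n|}\sum_{c,k\in\cF_n}\int\frac{w(c,z)\,w(k,z)}{w(\cF_n,z)}\,\phi(k\cdot z)\,dm(z)=\int\phi\,dm .$$
\item[(b)] For a.e.\ $z\in\Om$ and every $E\subset G$ with $w(E,z)<+\infty$, we have $p_n(E,z)\to0$. Indeed, a finite set $L$ is contained in $\cF_nc^{-1}$ for a proportion of $c\in\cF_n$ that tends to $1$. So $\limsup_np_n(E,z)\le w(E,z)/w(L,z)$, and Lemma \ref{lem.maharam} applies.
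\item[(c)] We have $\sum_g|p_n(ga,a^{-1}\cdot z)-p_n(g,z)|\le|a\cF_n\sd\cF_n|/|\cF_n|$. This holds because the cocycle identity gives $p_{n,c}(ga,a^{-1}\cdot z)=p_{n,ac}(g,z)$.
\end{itemize}

\begin{lemma}\label{lem.exceptional}
Let $b\in G$ and $\eps>0$, and put $N_g=\{u\in X_0\mid|\log f_{gb}(u)-\log f_g(u)|>\eps\}$. For every $a\in G$, the functions
$$\phi_{n,a}(z)=p_n\bigl(\{g\in G\mid x_a\in N_{ga}\},z\bigr)$$
tend to zero in measure on $\Om$.
\end{lemma}
\begin{proof}
There is a constant $C$, depending only on $\eps$, such that $\mu_g(N_g)\le C\,H^2(\mu_{gb},\mu_g)$. Take $a\ne a'$ in $G$. By the Cauchy--Schwarz inequality,
$$\int_{N_{ga}\times N_{ga'}}\sqrt{f_{ga}(u)f_{ga'}(v)}\,d\mu_e(u)\,d\mu_e(v)\le\mu_{ga}(N_{ga})+\mu_{ga'}(N_{ga'}).$$
By \eqref{eq.right}, Lemma \ref{lem.diss} and \eqref{eq.w}, the set of $g$ for which both $x_a\in N_{ga}$ and $x_{a'}\in N_{ga'}$ has finite $w(\cdot,z)$-mass, for a.e.\ $z$. So by (b), for every finite $L\subset G$,
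$$\limsup_n\sum_{a\in L}\phi_{n,a}(z)\le1\quad\text{for a.e.\ } z\in\Om .$$
By (c), $\phi_{n,a}(z)-\phi_{n,e}(a^{-1}\cdot z)\to0$ uniformly. Every weak$^*$ limit point $\phi$ of $(\phi_{n,e})_n$ in $L^\infty(\Om)$ therefore satisfies $\sum_{a\in G}\phi(a^{-1}\cdot z)\le1$ a.e. By \eqref{eq.rec} and Lemma \ref{lem.maharam}, $\phi=0$. As $\phi_{n,e}\ge0$, we get $\|\phi_{n,e}\|_1\to0$. Then also $\phi_{n,a}\to0$ in measure.
\end{proof}

To pass from permutation invariance to ergodicity, we use a Hewitt--Savage type argument, related to the criteria in \cite{AP77}. Define
$$D=\Bigl\{(u,v)\in X_0\times X_0\Bigm|\sum_{h\in G}\min\{f_h(u),f_h(v)\}=+\infty\Bigr\}.$$
We write the elements of $X$ as $x=(x_e,\bar x)$.

\begin{lemma}\label{lem.exchange}
If $F\in L^\infty(X)$ is $\cS_G$-invariant, then $F(u,\bar x)=F(v,\bar x)$ for a.e.\ $(u,v)\in D$ and a.e.\ $\bar x$.
\end{lemma}
\begin{proof}
Define the seminorm
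$$I(\phi)=\int_D\int_X|\phi(u,\bar x)-\phi(v,\bar x)|\,d\mu(x)\,d\mu_e(u)\,d\mu_e(v)\le2\|\phi\|_2 .$$
Let $F_0$ be a bounded function of the coordinates in a finite set $K\ni e$. By the definition of $D$, we can choose symmetric Borel functions $q_h$, for $h\notin K$, with
$$0\le q_h(u,v)\le\min\{f_h(u),f_h(v)\}\quad\text{and}\quad\sum_{h\notin K}q_h=1_D .$$
Fix $h\notin K$, and let $x^{u,v}$ be obtained from $x$ by putting $u$ in position $e$ and $v$ in position $h$. Since $F(x^{u,v})=F(x^{v,u})$, we have a.e.
$$|F_0(u,\bar x)-F_0(v,\bar x)|\le|F-F_0|(x^{u,v})+|F-F_0|(x^{v,u}).$$
Multiply by $q_h(u,v)$, integrate, and sum over $h$. This gives
$$I(F_0)\le2\int_X|F-F_0|\,W\,d\mu,\quad\text{where}\quad W(x)=\sum_{h\notin K}\frac{q_h(x_e,x_h)}{f_h(x_h)} .$$
Conditionally on $x_e$, the terms of $W$ are independent, lie in $[0,1]$ and have total expectation at most $1$. So $\|W\|_2^2\le2$, and $I(F)\le(2+2\sqrt2)\|F-F_0\|_2$. Letting $F_0$ tend to $F$, we get $I(F)=0$.
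\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.hopf}]
1.\ It suffices to consider the transposition $\si$ of $e$ and $b\ne e$. Then $\si_g=g\si g^{-1}$ is the transposition of $g$ and $gb$, and
$$\Delta_g(x):=\log\om(\si_g,g\cdot x)=\log\frac{f_{gb}}{f_g}(x_e)-\log\frac{f_{gb}}{f_g}(x_b).$$
Fix $\eps>0$ and put $E(x)=\{g\mid|\Delta_g(x)|>\eps\}$. Note that $E(\si\cdot x)=E(x)$. Lemma \ref{lem.exceptional}, applied with $\eps/2$ and with $(e,b)$ and $(b,b^{-1})$ in the role of $(a,b)$, shows that
\begin{equation}\label{eq.Esmall}
p_n(E(x),z)\to0\quad\text{in measure on }\Om .
\end{equation}
Because of (b), it follows that $w(G\setminus E(x),z)=+\infty$ a.e.\ on $\Om$. By \eqref{eq.w}, also $\sum_{g\notin E(x)}\om(g,x)=+\infty$ a.e.\ on $\cC$. Since
$$\om(g,\si\cdot x)\,\om(\si,x)=e^{\Delta_g(x)}\,\om(g,x),$$
we conclude that $\si\cdot\cC=\cC$, up to measure zero.

Similarly, $w(g,\si\cdot z)\,w(\si,z)/w(g,z)=w(\si_g,g\cdot z)$, and this lies in $[e^{-2\eps},e^{2\eps}]$ if $g\notin E(x)$. After conditioning on $G\setminus E(x)$, the ratio of the measures $p_{n,c}(\cdot,z)$ and $p_{n,c}(\cdot,\si\cdot z)$ thus lies in $[e^{-4\eps},e^{4\eps}]$. Averaging over $c$, we find
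\begin{equation}\label{eq.pclose}
\|p_n(\cdot,z)-p_n(\cdot,\si\cdot z)\|\le2p_n(E(x),z)+2p_n(E(x),\si\cdot z)+e^{4\eps}-1 .
\end{equation}
Let $\phi$ be a bounded function on $X\times\R\times Y$ that involves only finitely many coordinates of $X$ and is $C$-Lipschitz in $t$. The points $g\si\cdot z$ and $g\cdot z$ differ only in the coordinates $g$ and $gb$, and by $\Delta_g(x)$ in the variable $t$. So $|\phi(g\si\cdot z)-\phi(g\cdot z)|\le C\eps$ for all $g$ outside the union of $E(x)$ and a fixed finite set. As $\eps$ is arbitrary, (b), \eqref{eq.Esmall} and \eqref{eq.pclose} imply that
$$(\Phi_n\phi)\circ\si-\Phi_n\phi\to0\quad\text{in measure on }\Om .$$
By (a) and density, this holds for all $\phi\in L^1(\Om,m)$. If $F$ is $G$-invariant, then $\Phi_nF=F$, and hence $F\circ\si=F$.

2.\ We first prove that for a.e.\ $x\in\cC$, we have $(x_e,x_b)\in D$ for all $b\ne e$. Fix $M>0$ and let $V$ be the set of $(u,v)$ with $\sum_h\min\{f_h(u),f_h(v)\}\le M$. The numbers $m_g=\int_V\min\{f_g(u),f_g(v)\}\,d\mu_e^2$ are summable. Writing a product as the minimum times the maximum, the Cauchy--Schwarz inequality gives $\int_V\sqrt{f_g(u)f_g(v)}\,d\mu_e^2\le\sqrt{2m_g}$. So for all $a,b\in G$,
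$$\int_V\sqrt{f_{ga}(u)f_{gb}(v)}\,d\mu_e^2\le\sqrt2\,\bigl(\sqrt{m_g}+H(\mu_{ga},\mu_g)+H(\mu_{gb},\mu_g)\bigr).$$
By \eqref{eq.right}, the right hand side is square summable in $g$ for the weights $e^{-R(g)}$. So Lemma \ref{lem.diss} applies to any four distinct elements $a,b,a',b'$, with $V_g=V\times V$. It shows that the set of $x\in\cC$ with $(x_a,x_b)\in V$ and $(x_{a'},x_{b'})\in V$ is null. In particular, for a.e.\ $x\in\cC$, only finitely many $g$ satisfy $(x_g,x_{gb})\in V$. By \eqref{eq.rec}, there are none. Letting $M\to+\infty$ proves the assertion.

Let $\cA\subset L^\infty(X_0)$ be the von Neumann subalgebra of functions $\phi$ with $\phi(u)=\phi(v)$ for a.e.\ $(u,v)\in D$. Let $A_i\subset X_0$ be its atoms. Taking for $\phi$ a generator of $\cA$, we see that $D\subset\bigcup_i(A_i\times A_i)$, up to measure zero. Hence $\cC\subset\bigcup_iA_i^G$. If $\mu(A_i^G)>0$, then $\mu_h(A_i)\to1$ as $h\to\infty$. So exactly one atom $C_0$ satisfies $\mu(C_0^G)>0$, and $\cC\subset C_0^G$.

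Let $F\in L^\infty(X)$ be $\cS_G$-invariant. By Lemma \ref{lem.exchange}, the restriction of $F$ to $C_0^G$ does not depend on $x_e$. By invariance, it does not depend on any single coordinate, so it is constant by Kolmogorov's zero-one law. Taking $F=1_\cC$ gives $\cC=C_0^G$, and we have shown that $\cS_G\actson\cC$ is ergodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorem \ref{thm.hopf}, we have $\cC=C_0^G$, and every $G$-invariant $F\in L^\infty(\cC\times Y)$ depends only on $y$. If $G\actson Y$ is ergodic, $F$ is constant.
\end{proof}

\section{The marginals of actions with a nontrivial flow}\label{sec.structure}

This section is devoted to the following description of the marginals.

\begin{theorem}\label{thm.structure}
Let $G$ be amenable and not locally finite. Let $G\actson(X,\mu)$ be a conservative nonsingular Bernoulli action, and assume that the associated flow of $\cS_G\actson X$ is nontrivial. There exist a probability measure $\nu\sim\mu_e$, Borel maps $J_h:X_0\to\R$ and real numbers $s_h\to0$ with the following properties.
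\begin{enumerate}
\item The $\mu_h'=e^{s_h+J_h}\,\nu$ are probability measures and $\sum_hH^2(\mu_h,\mu_h')<+\infty$.
\item For a.e.\ $u\in X_0$, we have $J_h(u)=0$ for all but finitely many $h\in G$.
\item The sets $\cJ(u)=\{J_h(u)\mid h\in G\}\setminus\{0\}$ satisfy $\displaystyle\int_{X_0}\sum_{t\in\cJ(u)}e^t\,d\nu(u)<+\infty$.
\end{enumerate}
\end{theorem}

In point 3, each value is counted once, however often it is taken.

We keep the hypotheses of Theorem \ref{thm.structure} for the rest of the section. Take $\pi:X\to Z$ as in \eqref{eq.pi} for $\Gamma=\cS_G$. Since $\Lambda\ne\R$, we can fix $0<\delta\le1/2$ with $\Lambda\cap[-20\delta,20\delta]=\{0\}$. For $h,k\in G$, put
$$r_{hk}=\log(f_h/f_k),\qquad D_{hk}=\{u\in X_0\mid|r_{hk}(u)|\le\delta\},$$
$$\vphi_{hk}(u,v)=1_{D_{hk}}(u)\,1_{D_{hk}}(v)\,(r_{hk}(u)-r_{hk}(v))^2\le4\delta^2 .$$
We call a family of Borel functions $\alpha_{hk}:X_0\to[0,+\infty)$ \emph{admissible} if $\alpha_{hk}=\alpha_{kh}$ and $\sum_k\alpha_{hk}\le f_h$ for all $h$.

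The next lemma says that transpositions with a small Radon--Nikodym derivative have bounded total variance. For a fixed family of disjoint transpositions, this is essentially the variance criterion of \cite[Theorem 3.1]{Ore66}. We need the partner of a coordinate to depend on the value of that coordinate.

\begin{lemma}\label{lem.variance}
There is a constant $C_1$ such that for every admissible family,
\begin{equation}\label{eq.variance}
\sum_{h,k\in G}\iint\vphi_{hk}(u,v)\,\alpha_{hk}(u)\,d\mu_e(u)\,d\mu_k(v)\le C_1 .
\end{equation}
\end{lemma}
\begin{proof}
Put $\Sigma=\{s\in\R\mid\delta/3\le|s|\le20\delta\}$. For a.e.\ $x$, the number $\min_{s\in\Sigma}d(s\cdot\pi(x),\pi(x))$ is strictly positive. Choose $\eps>0$ such that it exceeds $2\eps$ outside a set of measure $10^{-4}$. Choose a map $X\to Z$ that depends only on the coordinates in a finite set $K$, and is within $\eps$ of $\pi$ outside a set of measure $10^{-4}$. Whenever $x$ and $x'$ are random points of law $\mu$ that agree on $K$, we then have
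\begin{equation}\label{eq.unlikely}
\bP\bigl(\pi(x')\in\Sigma\cdot\pi(x)\bigr)\le3\cdot10^{-4}<1/3200 .
\end{equation}
We prove the lemma with $C_1=(8|K|+22)\delta^2$. The terms of \eqref{eq.variance} with $h\in K$ or $k\in K$ add up to at most $8|K|\delta^2$, and those with $h=k$ vanish. So if the lemma fails, there is an admissible family with sum at least $22\delta^2$, such that $\alpha_{hk}=0$ unless $h,k$ are distinct elements of a finite set $L\subset G\setminus K$.

Let $(x_h,\tau_h)_{h\in G}$ be independent, with $x_h$ of law $\mu_h$ and with a mark $\tau_h\in L\cup\{*\}$ satisfying
$$\bP(x_h\in du,\ \tau_h=k)=\tfrac14\alpha_{hk}(u)\,d\mu_e(u)\quad\text{for } k\in L .$$
Then $\bP(x_h\in du,\ \tau_h=*)=f_h^*(u)\,d\mu_e(u)$, with $\frac34f_h\le f_h^*\le f_h$. Call an ordered pair $(h,k)$ \emph{active} if
$$\tau_h=k,\qquad\tau_k=*,\qquad x_h,x_k\in D_{hk},\qquad\tau_l\notin\{h,k\}\ \text{ for all } l\notin\{h,k\} .$$
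Distinct active pairs are disjoint. Let $S$ be the sum of $\vphi_{hk}(x_h,x_k)$ over the active pairs, and put
$$M=\sum_{h,k}\bE\bigl[1_{\{\tau_h=k,\,\tau_k=*\}}\,\vphi_{hk}(x_h,x_k)\bigr]\ge\tfrac3{16}\cdot22\,\delta^2\ge4\delta^2 .$$
The last condition in the definition of an active pair is independent of the others. By admissibility, it fails with probability at most $\frac14\sum_l\int(\alpha_{lh}+\alpha_{lk})\,d\mu_e\le\frac12$. So $\bE S\ge M/2$. By disjointness and independence, $\bE S^2\le4\delta^2M+M^2\le2M^2$. The Paley--Zygmund inequality gives $\bP(S\ge\delta^2)\ge1/32$.

To \emph{reverse} an active pair $(h,k)$, we exchange $x_h$ and $x_k$, and put $\tau_h=*$ and $\tau_k=h$. This makes $(k,h)$ active and leaves the set of the other active pairs unchanged. Since $\alpha_{hk}=\alpha_{kh}$, it multiplies the density of the configuration by $f_h^*(x_k)/f_k^*(x_k)\in[1/3,3]$. We now condition on the class of $(x,\tau)$ modulo reversals. The unordered active pairs and their values $\vphi_{hk}(x_h,x_k)$ are then fixed. Their orientations are independent, and each orientation has probability in $[1/4,3/4]$.

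If $S<\delta^2$, put $x'=x$. Otherwise, select active pairs in a fixed order, until their values $\vphi_1,\dots,\vphi_n$ have a sum in $[\delta^2,5\delta^2]$. Let $x'$ be obtained by resampling the orientations of these pairs independently. Then $x'$ has law $\mu$, agrees with $x$ on $K$ and is a finite permutation of $x$. By \eqref{eq.pi},
$$\pi(x')=s\cdot\pi(x)\quad\text{with}\quad s=\sum_{i=1}^n\eps_i\sqrt{\vphi_i} .$$
Conditionally on the class, the $\eps_i\in\{-1,0,1\}$ are independent and symmetric, and each is nonzero with probability in $[3/8,1/2]$. The conditional moments therefore satisfy
$$\tfrac38\delta^2\le\bE s^2\le\tfrac52\delta^2\quad\text{and}\quad\bE s^4\le3(\bE s^2)^2+4\delta^2\,\bE s^2\le14(\bE s^2)^2 .$$
By the Paley--Zygmund inequality, $|s|\ge\delta/3$ with conditional probability at least $1/56$. By Chebyshev's inequality, $|s|>20\delta$ with conditional probability at most $1/160$. Altogether,
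$$\bP\bigl(\pi(x')\in\Sigma\cdot\pi(x)\bigr)\ge\tfrac1{32}\bigl(\tfrac1{56}-\tfrac1{160}\bigr)>\tfrac1{3200},$$
which contradicts \eqref{eq.unlikely}.
\end{proof}

Put $\kappa=\delta/5$ and $\eps_0=(1-e^{-\kappa/16})/3$. By Chebyshev's inequality, every probability measure $\nu=f\mu_e$ with $H(\mu_h,\nu)\le\eps_0$ satisfies
\begin{equation}\label{eq.overlap}
\nu\bigl(\{u\mid f(u)>0,\ |\log(f_h/f)(u)|<\kappa/8\}\bigr)\ge3/4 .
\end{equation}

\begin{lemma}\label{lem.round}
Let $\cB$ be a family of disjoint subsets of $G$, called blocks, of one of the following kinds.
\begin{itemize}
\item[(i)] Every block $B$ is finite and $H(\mu_h,\mu_k)\le\eps_0$ for all $h,k\in B$.
\item[(ii)] We have $\cB=\{G\}$, and $\mu_h$ converges in Hellinger distance as $h\to\infty$.
\end{itemize}
For $h\in\bigcup\cB$, there are probability measures $\mu_h'=e^{s_h}\psi_h\,\mu_e$ with the following properties.
\begin{enumerate}
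\item We have $\sum_hH^2(\mu_h,\mu_h')<+\infty$ and $|\log\psi_h-\log f_h|\le4\kappa$.
\item If $h,k$ lie in the same block and $\psi_h(u)\ne\psi_k(u)$, then $|\log\psi_h(u)-\log\psi_k(u)|\ge\kappa$.
\item We have $|s_h|\le\kappa/4$ for all but finitely many $h$. In case (ii), $s_h\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\bf Step 1.} We choose for each block $B$ a probability measure $\nu_B=f_B\mu_e$. For $h\in B$, we then write $r_h=\log(f_h/f_B)$ on $\{f_B>0\}$, and $U_h=\{f_B>0,\ |r_h|<\kappa/8\}$. The choice will ensure that
\begin{equation}\label{eq.step1}
\sum_{B\in\cB}\sum_{h\in B}\iint_{U_h\times U_h}(r_h(u)-r_h(v))^2\,d\nu_B(u)\,d\nu_B(v)\le e^\delta C_1 .
\end{equation}
In case (i), apply Lemma \ref{lem.variance} with $\alpha_{hk}=|B|^{-1}\min\{f_h,f_k\}$ for $h,k$ in the same block $B$, and $\alpha_{hk}=0$ otherwise. We get
$$\sum_B\frac1{|B|}\sum_{k\in B}\ \sum_{h\in B}\iint\vphi_{hk}\,d\mu_k\,d\mu_k\le e^\delta C_1 .$$
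Take $\nu_B=\mu_k$, where $k\in B$ minimizes the inner sum.

In case (ii), let $\nu_G$ be the limit of the $\mu_h$, and take distinct $k_n\in G$ with $f_{k_n}\to f_G$ a.e. Given distinct $h_1,\dots,h_l\in G$ and large $n$, apply Lemma \ref{lem.variance} with $\alpha_{hk}=\min\{f_h,f_k\}$ when $\{h,k\}=\{h_i,k_{n+i}\}$ for some $i\le l$, and $\alpha_{hk}=0$ otherwise. Letting $n\to+\infty$, Fatou's lemma bounds the corresponding partial sum of \eqref{eq.step1}.

Call $h\in B$ \emph{good} if $H(\mu_h,\nu_B)\le\eps_0$. At most finitely many $h$ are not good, and for these we put $t_h=0$. For good $h$, we have $\nu_B(U_h)\ge3/4$ by \eqref{eq.overlap}, and we let $t_h$ be the $\nu_B$-average of $r_h$ over $U_h$. Then $|t_h|\le\kappa/8$, and $t_h\to0$ in case (ii). By \eqref{eq.step1}, the numbers
$$e_h=\int_{U_h}(r_h-t_h)^2\,d\nu_B$$
are summable.

{\bf Step 2.} Put $\gamma_h=\log f_h-t_h$. For a block $B$, a point $u\in X_0$ and a bounded interval $A$, define
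\begin{equation}\label{eq.V}
V_{B,u}(A)=\min_{s\in\overline A}\ \sum_{\substack{h\in B\text{ good}\\ \gamma_h(u)\in A}}f_h(u)\,(\gamma_h(u)-s)^2 .
\end{equation}
The sum is a convex, lower semicontinuous function of $s$ with values in $[0,+\infty]$, and a minimizer in $\overline A$ is also a minimizer in $\R$. We claim that for every partition $\cP$ of $\R$ into intervals of length $4\kappa$,
\begin{equation}\label{eq.step2}
\int_{X_0}\sum_{B\in\cB}\sum_{A\in\cP}V_{B,u}(A)\,d\mu_e(u)<+\infty .
\end{equation}
Let $L$ be a finite set of good elements, and define $V^L_{B,u}(A)$ by summing only over $h\in L$. For fixed $u$, divide $L$ into classes according to the block containing $h$ and the interval of $\cP$ containing $\gamma_h(u)$. Put
$$\alpha_{hk}(u)=\frac{f_h(u)f_k(u)}{\sum_{l\in Q}f_l(u)}\quad\text{if $h,k$ lie in the same class $Q$,}$$
and $\alpha_{hk}(u)=0$ otherwise. This family is admissible, and
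$$\sum_{h,k}\alpha_{hk}(u)\,(\gamma_h(u)-\gamma_k(u))^2=2\sum_{B,A}V^L_{B,u}(A).$$
Assume that $\alpha_{hk}(u)>0$, with $h,k\in B$. Then $|r_{hk}(u)|\le4\kappa+\kappa/4$, so that $u\in D_{hk}$. For $v\in U_h\cap U_k\subset D_{hk}$, we have
$$\gamma_h(u)-\gamma_k(u)=(r_{hk}(u)-r_{hk}(v))+(r_h(v)-t_h)-(r_k(v)-t_k).$$
Moreover, $\nu_B(U_h\cap U_k)\ge1/2$, and $\nu_B\le e^\kappa\mu_k$ on this set. Squaring and averaging over $v$, we find
$$(\gamma_h(u)-\gamma_k(u))^2\le6\Bigl(e^\kappa\int\vphi_{hk}(u,v)\,d\mu_k(v)+e_h+e_k\Bigr).$$
By Lemma \ref{lem.variance}, $\int\sum_{B,A}V^L_{B,u}(A)\,d\mu_e(u)\le3e^\kappa C_1+6\sum_he_h$. When $L$ increases to the set of all good elements, $V^L_{B,u}(A)$ increases to $V_{B,u}(A)$, because $\overline A$ is compact. This proves \eqref{eq.step2}.

{\bf Step 3.} Fix $B$ and $u$. Put $I_j=[2j\kappa,2(j+1)\kappa)$ for $j\in\Z$, and let $c_j\in\overline{I_j}$ be the smallest minimizer in \eqref{eq.V} for $A=I_j$. Call $\{j,j+1\}$ a close pair if $c_{j+1}-c_j<\kappa$. Since $c_{j+2}-c_j\ge2\kappa$, close pairs are disjoint. For a close pair, convexity shows that \eqref{eq.V} for $A=I_j\cup I_{j+1}$ has a minimizer in $[c_j,c_{j+1}]$. We let $\Theta_{B,u}$ be equal to the smallest such minimizer on $I_j\cup I_{j+1}$. On each remaining interval $I_j$, we put $\Theta_{B,u}=c_j$.

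Distinct values of $\Theta_{B,u}:\R\to\R$ differ by at least $\kappa$, and $|\Theta_{B,u}(t)-t|\le3\kappa$ for all $t$. All choices are Borel in $u$. For $h\in B$, define
$$\psi_h(u)=\exp\bigl(\Theta_{B,u}(\gamma_h(u))\bigr)\quad\text{and}\quad\theta_h=\log\psi_h-\gamma_h .$$
Then $|\theta_h|\le3\kappa$ and
$$\sum_{h\in B\text{ good}}f_h(u)\,\theta_h(u)^2\le\sum_{j\in\Z}V_{B,u}(I_j\cup I_{j+1}).$$
Applying \eqref{eq.step2} to even and to odd $j$, we get $\sum_h\int\theta_h^2\,d\mu_h<+\infty$. Let $\mu_h'$ be the probability measure proportional to $e^{\theta_h}\mu_h$. Then $\mu_h'=e^{s_h}\psi_h\mu_e$, with $s_h=t_h-\log\int e^{\theta_h}d\mu_h$. As the $\theta_h$ are uniformly bounded, both $(s_h-t_h)^2$ and $H^2(\mu_h,\mu_h')$ are at most a constant times $\int\theta_h^2\,d\mu_h$. The three properties follow.
\end{proof}

The rounding converts squared Hellinger distances into total variation distances. Let $h,k$ lie in the same block, with $|s_h|,|s_k|\le\kappa/4$, and put $E=\{\psi_h\ne\psi_k\}$. On $E$, we have $|\log d\mu_h'/d\mu_k'|\ge\kappa/2$. Outside $E$, the two measures are proportional, so that their difference there has norm $|\mu_h'(E)-\mu_k'(E)|$. Hence there is a constant $C_2$, depending only on $\kappa$, such that
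\begin{equation}\label{eq.l1}
\tfrac12\|\mu_h'-\mu_k'\|\le\mu_h'(E)+\mu_k'(E)\le C_2\,H^2(\mu_h',\mu_k').
\end{equation}

For a finite symmetric set $S\subset G$, let $\Gamma_S$ be the graph on $G$ with edges $\{h,sh\}$, $s\in S$. A \emph{ray} is an infinite injective path. If $S$ generates an infinite subgroup and $K\subset G$ is finite, every finite component of $\Gamma_S\setminus K$ is adjacent to $K$. So all but finitely many elements of $G$ lie in infinite components of $\Gamma_S\setminus K$.

\begin{lemma}\label{lem.converge}
The measures $\mu_h$ converge in Hellinger distance as $h\to\infty$.
\end{lemma}
\begin{proof}
We claim that for all $S$ and $0<\eps\le\eps_0/4$, there is a finite set $K$ such that $H(\mu_h,\mu_k)\le\eps$ whenever $h,k$ lie in the same component of $\Gamma_S\setminus K$.

Assume the contrary. By \eqref{eq.R}, only finitely many edges $\{h,k\}$ have $H(\mu_h,\mu_k)>\eps$. We can thus find infinitely many disjoint simple paths $B_n$, from $h_n$ to $k_n$, that avoid these edges and on which $k_n$ is the first vertex with $H(\mu_{h_n},\mu_{k_n})>\eps$. Case (i) of Lemma \ref{lem.round} applies to the blocks $B_n$. By \eqref{eq.R}, the sum of $H^2(\mu_h',\mu_k')$ over all edges of all these paths is finite. By \eqref{eq.l1} and the triangle inequality, $\|\mu_{h_n}'-\mu_{k_n}'\|\to0$. Then $H(\mu_{h_n},\mu_{k_n})\to0$, a contradiction.

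By the claim, $\mu_h$ is Cauchy, and thus convergent, along every ray. If $S$ generates an infinite subgroup, the claim also shows that all but finitely many $\mu_h$ are within $\eps$ of the limit along some ray of $\Gamma_S$. It remains to find such a set $S$ for which all rays give the same limit.

First assume that some $S$ generates an infinite subgroup that is not virtually cyclic. Any two rays of $\Gamma_S$ lie in the subgroup generated by a finite symmetric set $S'\supset S$. This subgroup is amenable and not virtually cyclic, so it has one end by Stallings' theorem. For every finite $K$, the two rays thus eventually lie in one component of $\Gamma_{S'}\setminus K$. By the claim, their limits agree.

Otherwise, since $G$ is not locally finite, it has an element $b$ of infinite order. Take $S=\{b,b^{-1}\}$ and write $\nu_h^\pm=\lim_{n\to\pm\infty}\mu_{b^nh}$. For every $h\in G$, the group $\langle b,h\rangle$ is virtually cyclic, so that $h^{-1}b^lh=b^{\pm l}$ for some $l\ge1$. By \eqref{eq.R}, $H(\mu_{hk},\mu_k)\to0$ as $k\to\infty$. It follows that $\{\nu_h^+,\nu_h^-\}=\{\nu_e^+,\nu_e^-\}$.

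Assume that $\nu_e^+\ne\nu_e^-$. By the claim, there is a finite set meeting every coset $\langle b\rangle h$, so that $\langle b\rangle$ has finite index. Also, $R(b^n)\ge\sum_jH^2(\mu_{b^{j+n}},\mu_{b^j})$ grows at least linearly in $|n|$. Hence $\sum_ge^{-R(g)}<+\infty$, and the action is dissipative by Lemma \ref{lem.diss}. This contradiction shows that $\nu_e^+=\nu_e^-$.
\end{proof}

The limit measure could a priori vanish on a nonnegligible subset of $X_0$. We exclude this with the following counting lemma.

\begin{lemma}\label{lem.count}
Let $p:G\to[0,+\infty)$ tend to zero at infinity, and assume that $\ell(g)=\sum_h|p(gh)-p(h)|$ is finite for all $g\in G$. Then $\sum_gp(g)^2e^{-c\,\ell(g)}<+\infty$ for all $c>0$.
\end{lemma}
\begin{proof}
Fix a finite symmetric set $S$ generating an infinite subgroup, and put $\ell_0=\sum_{s\in S}\ell(s)$. For $\eps>0$ and $n\ge1$, put
$$Q=\{g\in G\mid p(g)>2\eps,\ \ell(g)\le n\}\quad\text{and}\quad r=2(n+\ell_0)/\eps .$$
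We prove that $|Q|\le24r$. The lemma then follows by summing over dyadic ranges of $p$ and unit ranges of $\ell$.

Assume that $Q\ne\emptyset$. The finite sets $A_t=\{p>t\}$, $t>0$, satisfy $\int_0^\infty|gA_t\sd A_t|\,dt=\ell(g)$. So for some $t\in[\eps,2\eps]$, the set $A=A_t$ contains $Q$ and satisfies
$$\frac1{|Q|}\sum_{g\in Q}|gA\sd A|+\sum_{s\in S}|sA\sd A|\le\frac r2 .$$
We may assume that $|A|>r$. The symmetric set $B=\{g\mid|gA\sd A|\le r\}$ contains $e$, $S$ and at least half of $Q$. Put $k=\lfloor|A|/r\rfloor\ge|A|/(2r)$. For $g\in B^k$, we have $|gA\cap A|\ge|A|/2$. Since $\sum_g|gA\cap A|=|A|^2$, we get $|B^k|\le2|A|$.

The Cayley graph of $\langle B\rangle$ w.r.t.\ $B$ is infinite, so it contains a geodesic $e=g_0,\dots,g_{k-1}$. The balls $Bg_0,Bg_3,Bg_6,\dots$ are disjoint subsets of $B^k$, so that $|B^k|\ge k|B|/3$. Therefore $|Q|\le2|B|\le12|A|/k\le24r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.structure}]
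By Lemma \ref{lem.converge}, $\mu_h$ converges to a probability measure $\nu=f\mu_e$. Take $\psi_h$, $s_h$ and $\mu_h'$ from case (ii) of Lemma \ref{lem.round}. Then $\psi_h\to f$ in $L^1(\mu_e)$. We have
$$\sum_hH^2(\mu_{gh}',\mu_h')\le3R(g)+6\sum_hH^2(\mu_h,\mu_h').$$
The estimate \eqref{eq.l1} applies to all pairs $(gh,h)$, apart from a number of exceptions that is bounded independently of $g$. So there is a constant $C_3$ such that
\begin{equation}\label{eq.flux}
\sum_{h\in G}\int_{\{\psi_{gh}\ne\psi_h\}}(\psi_{gh}+\psi_h)\,d\mu_e\le C_3(1+R(g))\quad\text{for all } g\in G .
\end{equation}

We first show that $N=\{f=0\}$ is $\mu_e$-null. The function $p(h)=\int_N\psi_h\,d\mu_e$ tends to zero at infinity. With the notation of Lemma \ref{lem.count}, \eqref{eq.flux} gives
$$\ell(ga)\le\ell(g)+\ell(a)\le C_3(1+R(g))+\ell(a).$$
So $\sum_ge^{-R(g)}p(ga)^2<+\infty$ for every $a\in G$. Let $L\subset G$ have four elements. Then
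$$\int_{N^L}\prod_{a\in L}f_{ga}(u_a)^{1/2}\,d\mu_e^L(u)\le\prod_{a\in L}\mu_{ga}(N)^{1/2}\le e^{8\kappa}\sum_{a\in L}p(ga)^2 .$$
By Lemma \ref{lem.diss} and conservativeness, $\{x\mid x_L\in N^L\}$ is null. Hence $N$ is null and $\nu\sim\mu_e$. Put $J_h=\log(\psi_h/f)$. Point 1 holds.

Fix a finite symmetric set $S$ generating an infinite subgroup. By \eqref{eq.flux}, the function
$$T(u)=\sum_{s\in S}\ \sum_{h\,:\,\psi_{sh}(u)\ne\psi_h(u)}\psi_h(u)$$
is $\mu_e$-integrable. Let $W\subset G$ be any infinite set. Along some sequence in $W$, we have $\psi_h\to f$ a.e. By point 2 of Lemma \ref{lem.round}, for a.e.\ $u$ there is then an $h\in W$ with $\psi_h(u)=f(u)$. We apply this to the countably many infinite components $W$ of the graphs $\Gamma_S\setminus K$, with $K$ finite. Fix $u$ outside the resulting null sets, with $T(u)<+\infty$ and $f(u)>0$.

Put $A=\{h\mid\psi_h(u)\ne f(u)\}$. Every edge between $A$ and its complement contributes at least $f(u)$ to $T(u)$. So the set $K$ of endpoints of these edges is finite. Every component of $\Gamma_S\setminus K$ is contained in $A$ or disjoint from $A$. By the choice of $u$, the infinite ones are disjoint from $A$. So $A$ is finite, which is point 2.

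For $t\in\cJ(u)$, the set $\{h\mid J_h(u)=t\}$ is finite and nonempty, so some edge of $\Gamma_S$ leaves it. This edge gives a term $e^tf(u)$ of $T(u)$. Hence $f(u)\sum_{t\in\cJ(u)}e^t\le T(u)$, which proves point 3.
\end{proof}

\section{Poisson flows and finite base spaces}\label{sec.poisson}

We prove Theorems \ref{thmA} and \ref{thmC}. The first lemma is a converse to point 1 of Theorem \ref{thm.hopf}. For $G=\Z$, the associated flows of $G$ and $\cS_G$ were identified in \cite{BV21}.

\begin{lemma}\label{lem.converse}
Let \eqref{eq.action} be nonsingular and assume that $\mu_h$ converges in Hellinger distance as $h\to\infty$. Then every $\cS_G$-invariant $F\in L^\infty(X\times\R)$ is $G$-invariant.
\end{lemma}
\begin{proof}
Fix $g\in G$ and finite sets $K_n$ increasing to $G$. We modify the permutation $h\mapsto gh$ on the finitely many orbits $\langle g\rangle h$ that meet $K_n$. On a finite orbit, we replace it by the identity. On an infinite orbit, we take $l$ large, fix the points $g^jh$ with $|j|<l$, and send $g^{-l}h$ to $g^lh$. Since $H(\mu_{g^lh},\mu_{g^{-l}h})\to0$ as $l\to+\infty$, we obtain permutations $\si_n\in\cS_G\,g$ that fix $K_n$ pointwise and satisfy $\sum_hH^2(\mu_{\si_n(h)},\mu_h)\to0$.

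Then $\om(\si_n,\cdot)\to1$ in measure. By Scheff\'e's lemma, the finite measure $m=\mu\times(1+t^2)^{-1}dt$ satisfies $\|\si_nm-m\|\to0$. If $\phi\in L^\infty(X\times\R)$ involves finitely many coordinates and is continuous in $t$, then $\phi\circ\si_n\to\phi$ in $L^1(m)$. By approximation, the same holds for $F$. Since $F\circ\si_n=F\circ g$ for all $n$, we get $F\circ g=F$.
\end{proof}

We next need a compound Poisson approximation whose error does not grow with the number of factors. Such bounds, in sharper form, are due to Roos \cite{Roo99,Roo15}. We include a short proof by the Charlier--Parseval method of \cite{ZH08}.

\begin{lemma}\label{lem.poisson}
Let $\rho$ and $\beta_1,\dots,\beta_n$ be positive measures on $\R$, with $\beta_i\le\rho$ for all $i$ and $\|\rho\|\le1/2$. Put $\zeta_i=\beta_i+(1-\|\beta_i\|)\delta_0$. Then
$$\|\zeta_1*\cdots*\zeta_n-\cE(\beta_1+\cdots+\beta_n)\|^2\le2\|\rho\| .$$
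\end{lemma}
\begin{proof}
The total variation norm is lower semicontinuous under weak convergence. Pushing $\rho$ and the $\beta_i$ forward by maps with finite range that tend to the identity, we may assume that $\beta_i=\sum_{j=1}^dp_{ij}\delta_{t_j}$, with distinct $t_j$ and with $\lambda_j:=\sum_ip_{ij}>0$. We may also assume that all $\beta_i$ are nonzero. Put $\theta_i=\sum_jp_{ij}^2/\lambda_j$. Then
$$\theta:=\sum_i\theta_i\le\sum_j\max_ip_{ij}\le\|\rho\| .$$
Consider $n$ independent trials, where trial $i$ produces the outcome $j$ with probability $p_{ij}$, and otherwise produces nothing. Let $P$ be the law on $\{0,1,\dots\}^d$ of the vector counting the outcomes. Let $Q$ be the product of the Poisson laws with means $\lambda_j$. The two measures in the lemma are the images of $P$ and $Q$ under $m\mapsto\sum_jm_jt_j$. So it suffices to bound $\|P-Q\|$.

The Charlier polynomials $C_k$, indexed by $k\in\{0,1,\dots\}^d$, are defined by
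$$\prod_j(1+z_j)^{m_j}e^{-\lambda_jz_j}=\sum_kC_k(m)\,z^k .$$
They form an orthogonal basis of $L^2(Q)$, with $\|C_k\|_2^2=\prod_j\lambda_j^{k_j}/k_j!$. Integrating against $P$, we get
$$\prod_i(1+Z_i)e^{-Z_i}=\sum_k\Bigl\langle\frac{dP}{dQ},C_k\Bigr\rangle z^k,\quad\text{where } Z_i=\sum_jp_{ij}z_j .$$
Let the $z_j$ be independent, rotation invariant complex Gaussian variables with $\bE|z_j|^2=1/\lambda_j$. The monomials $z^k$ are then orthogonal, with $\bE|z^k|^2=\|C_k\|_2^{-2}$. Each $|Z_i|^2/\theta_i$ is exponentially distributed with mean $1$. By Parseval's identity, the inequality $|(1+Z)e^{-Z}|^2\le e^{|Z|^2}$ and convexity,
$$\Bigl\|\frac{dP}{dQ}\Bigr\|_2^2=\bE\prod_i|(1+Z_i)e^{-Z_i}|^2\le\bE\exp\Bigl(\sum_i|Z_i|^2\Bigr)\le\sum_i\frac{\theta_i}\theta\,\bE\exp\Bigl(\frac{\theta|Z_i|^2}{\theta_i}\Bigr)=\frac1{1-\theta} .$$
So $\|P-Q\|^2\le\|dP/dQ-1\|_2^2\le\theta/(1-\theta)\le2\|\rho\|$.
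\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By \cite[Theorem B]{BV21}, every Poisson flow is the associated flow of a weakly mixing nonsingular Bernoulli action of $G$.

Conversely, let $G\actson(X,\mu)$ be ergodic, and hence conservative. By Theorem \ref{thm.hopf},
$$L^\infty(X\times\R)^G\subset L^\infty(X\times\R)^{\cS_G} .$$
The trivial flow is a Poisson flow, so we may assume that the associated flow of $\cS_G\actson X$ is nontrivial. Take $\nu$, $J_h$, $s_h$ and $\mu_h'$ from Theorem \ref{thm.structure}. By Kakutani's theorem, $\mu\sim\prod_h\mu_h'$. We have $d\mu_h'/d\nu\to1$ a.e., so that the $\mu_h'$ satisfy \eqref{eq.bounded} and converge to $\nu$ in Hellinger distance. By Lemma \ref{lem.converse}, the inclusion above is an equality. By point 1 of Proposition \ref{prop.BV}, after translating by $s_h$, the associated flow of $G\actson X$ is the tail boundary flow of the measures
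$$\zeta_h=(-J_h)_*\mu_h' .$$
Let $\beta_h$ be the restriction of $\zeta_h$ to $\R\setminus\{0\}$, and put $C=\sup_he^{s_h}$. For a finite set $K\subset G$, define
$$N_K=\{u\in X_0\mid J_h(u)\ne0\text{ for some }h\notin K\}\quad\text{and}\quad\rho_K=C\int_{N_K}\sum_{t\in\cJ(u)}e^t\,\delta_{-t}\;d\nu(u).$$
Then $\beta_h\le\rho_K$ for all $h\notin K$. By points 2 and 3 of Theorem \ref{thm.structure}, we can choose finite sets $K_n$, strictly increasing to $G$, with $\|\rho_{K_n}\|\le4^{-n}$ for all $n\ge1$. Put $K_0=\emptyset$, and enumerate $G$ by listing the sets $B_n=K_{n+1}\setminus K_n$ one after the other.

Let $\eta_n$ be the convolution product of the $\zeta_h$, $h\in B_n$. By Lemma \ref{lem.poisson},
$$\Bigl\|\eta_n-\cE\Bigl(\sum_{h\in B_n}\beta_h\Bigr)\Bigr\|\le\sqrt2\cdot2^{-n}\quad\text{for all } n\ge1 .$$
By Section \ref{sec.tail}, the sequences $(\zeta_h)_h$, $(\eta_n)_n$ and $(\cE(\sum_{h\in B_n}\beta_h))_n$ have the same tail boundary flow. This is a Poisson flow.
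\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Assume first that the associated flow of $\cS_G\actson X$ is trivial, and let $G\actson Y$ be an ergodic pmp action. By Theorem \ref{thm.hopf}, every $G$-invariant function on $X\times\R\times Y$ depends only on $y$, and is therefore constant. So the action is of stable type III$_1$.

Otherwise, Theorem \ref{thm.structure} applies. As $X_0$ is finite, point 2 implies that $\mu_h'=\nu$ for all but finitely many $h$. Hence $\mu\sim\nu^G$.
\end{proof}

\section{Bernoulli actions of nonamenable groups}\label{sec.nonamenable}

We prove Theorem \ref{thmD}. The following simultaneous recurrence lemma holds for all countable groups. It takes the place of the strong conservativeness used in \cite{BKV19,BV20}.

\begin{lemma}\label{lem.simultaneous}
Let $G\actson(\Om,m)$ be a nonsingular action on a finite measure space, whose Radon--Nikodym cocycle satisfies $w(G,z)=+\infty$ a.e. Let $z_1,\dots,z_k$ be random points of $\Om$, each with a law that is absolutely continuous w.r.t.\ $m$. Assume that almost surely,
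$$\sup_{g\in G}|\log w(g,z_i)-\log w(g,z_1)|<+\infty\quad\text{for all } i .$$
Let $K_l\subset\Om$ be increasing measurable sets with conull union. Then almost surely, there is an $l$ such that infinitely many $g\in G$ satisfy $g\cdot z_i\in K_l$ for all $i$.
\end{lemma}
\begin{proof}
Take finite symmetric sets $B_n\ni e$ increasing to $G$. Define
$$N_n(z)=w(B_n,z),\qquad M_n(z)=\sum_{g\in B_n}\frac1{N_n(g\cdot z)},$$
$$q_n(g,z)=\sum_{c\in B_n\cap B_ng}\frac{w(c,z)}{N_n(z)}\cdot\frac1{M_n(c\cdot z)\,N_n(g\cdot z)} .$$
Summing first over $g\in B_nc$, we see that $\sum_gq_n(g,z)=1$. A change of variables gives, for $\phi\ge0$,
\begin{equation}\label{eq.onestep}
\int\sum_{c\in B_n}\frac{w(c,z)}{N_n(z)}\,\phi(c\cdot z)\,dm(z)=\int\phi\,M_n\,dm .
\end{equation}
Put $(\Psi_n\phi)(z)=\sum_gq_n(g,z)\phi(g\cdot z)$. By \eqref{eq.onestep} and a second change of variables,
$$\int\Psi_n\phi\,dm=\sum_{g\in B_n}\int(\phi/N_n)(g\cdot z)\,dm(z)=\int\phi\,dm .$$
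The second factor in the definition of $q_n$ is at most $1$. We split the sum according to whether $M_n(c\cdot z)\ge\eps$, and apply \eqref{eq.onestep} to the indicator function of $\{M_n<\eps\}$. This gives
$$\int q_n(g,z)\,dm(z)\le\frac1\eps\int\frac{dm(z)}{N_n(g\cdot z)}+\eps\,m(\Om).$$
Since $1\le N_n\to+\infty$ a.e., we get $\|q_n(g,\cdot)\|_1\to0$ for every $g\in G$. Finally, $N_n(g\cdot z)=w(B_ng,z)/w(g,z)$. So if $C^{-1}\le w(g,z)/w(g,z')\le C$ for all $g$, then $q_n(g,z)\le C^6q_n(g,z')$ for all $g$ and $n$.

Assume that the conclusion fails on an event $A$ of positive probability. We may assume that on $A$, all ratios $w(g,z_i)/w(g,z_1)$ lie in $[C^{-1},C]$. Put $T_l=\{g\mid g\cdot z_i\in K_l\text{ for all }i\}$. On $A$, this set is finite and
$$1\le\sum_{g\in T_l}q_n(g,z_1)+C^6\sum_{i=1}^k(\Psi_n1_{\Om\setminus K_l})(z_i).$$
The function $\Psi_n1_{\Om\setminus K_l}$ takes values in $[0,1]$ and has integral $m(\Om\setminus K_l)$. By absolute continuity, we can fix $l$ such that the last term has expectation at most $\bP(A)/2$ for all $n$. The first term is at most $1$ and tends to zero in probability on $A$. Integrating over $A$ gives a contradiction.
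\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
By \eqref{eq.bounded}, resampling finitely many coordinates of $x$ almost surely changes $\log\om(g,x)$ by an amount that is bounded in $g$. So $\cC$ is a tail set, and the action is conservative. If $t$ and $y$ are kept fixed, the change in $\log w(g,z)$ is bounded as well. By Lemma \ref{lem.maharam}, we can apply Lemma \ref{lem.simultaneous} to points of $\Om=X\times\R\times Y$ obtained from each other by such a resampling. We give $X_0$ and $Y$ compact metrizable topologies generating their Borel structures, and $X$ the product topology.

Let $G\actson Y$ be an ergodic pmp action and let $F\in L^\infty(X\times Y)$ be $G$-invariant. By Lusin's theorem, there are increasing compact subsets of $X\times Y$, with conull union, on which $F$ is continuous. Let $x'$ be obtained from $x$ by resampling $x_e$. By Lemma \ref{lem.simultaneous}, there almost surely is a sequence $g_n\to\infty$ such that $g_n\cdot(x,y)$ and $g_n\cdot(x',y)$ stay in one of these compact sets. The distance between these points tends to zero, so that $F(x,y)=F(x',y)$. Thus $F$ does not depend on $x_e$, and by invariance, on no $x_h$. So $F$ depends only on $y$ and is constant. This proves weak mixing.

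We next show that
\begin{equation}\label{eq.inclusion}
L^\infty(X\times\R)^G\subset L^\infty(X\times\R)^{\cS_G} .
\end{equation}
Take $\pi$ as in \eqref{eq.pi} for $\Gamma=G$. Choose increasing compact sets $L_l\subset X$, with conull union, on which $\pi$ is continuous, and put $K_l=L_l\times[-l,l]$. Let $u,v$ be independent of law $\mu_e$, and let $\bar x'$ be obtained from $\bar x$ by resampling finitely many coordinates. Apply Lemma \ref{lem.simultaneous} to the four points $(u,\bar x)$, $(v,\bar x)$, $(u,\bar x')$ and $(v,\bar x')$, with a common value of $t$. Almost surely, we find $g_n\to\infty$ such that the four translates stay in one $L_l$, and such that the four sequences $\log\om(g_n,\cdot)$ converge.

Put $s=\lim_n\log(f_{g_n}(v)/f_{g_n}(u))$. By \eqref{eq.pi} and the uniform continuity of $\pi$ on $L_l$,
$$\pi(v,\bar x)=s\cdot\pi(u,\bar x)\quad\text{and}\quad\pi(v,\bar x')=s\cdot\pi(u,\bar x').$$
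The first equation determines $s+\Lambda\in\R/\Lambda$ as a measurable function of $(u,v,\bar x)$. By the second equation and the zero-one law, this function does not depend on $\bar x$. Fixing a typical $v$, we find a Borel map $\beta:X_0\to\R$ such that $\beta(x_e)\cdot\pi(x)$ does not depend on $x_e$.

Apply this to $h^{-1}\cdot x$. Since $\log\om(h^{-1},x)+\log f_h(x_h)$ does not depend on $x_h$, it follows from \eqref{eq.pi} that $(\beta(x_h)+\log f_h(x_h))\cdot\pi(x)$ does not depend on $x_h$. So for every finite $L\subset G$, the map
$$x\mapsto\Bigl(\sum_{h\in L}\bigl(\beta(x_h)+\log f_h(x_h)\bigr)\Bigr)\cdot\pi(x)$$
does not depend on $x_L$, and is in particular invariant under the permutations of $L$. So is the function $\sum_{h\in L}\beta(x_h)$. Hence \eqref{eq.pi} holds for all $\si\in\cS_G$, which proves \eqref{eq.inclusion}.

By point 2 of Proposition \ref{prop.BV}, either $\mu\sim\nu^G$, or the associated flow of $\cS_G\actson X$ has a nonzero kernel. In the second case, \eqref{eq.inclusion} shows that the same holds for $G\actson X$, which is then of type III$_\lambda$ with $0<\lambda\le1$.
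\end{proof}

\begin{example}\label{ex.free}
Let $G$ be freely generated by $s_1,s_2,\dots$, and let $D_1,D_2,\dots$ enumerate the finite subsets of $G$. The graph with edges $\{h,s_nh\}$ is a tree, so there is a set $W\subset G$ with
$$s_nW\sd W=s_nD_n\sd D_n\quad\text{for all } n .$$
Choose a summable family $\eps_h\in(0,1)$, and let $\mu_h$ be the probability measure on $\{0,1\}$ giving mass $1-\eps_h$ to $1_W(h)$. The product measure is purely atomic, and its atoms are the indicator functions of the sets $W\sd D$, with $D$ finite. This countable set is $G$-invariant, so the action is nonsingular. Since $s_n$ fixes $W\sd D_n$, we have $\sum_g\om(g,x)=+\infty$ at every atom. On the other hand, the parity of $|D|$ is $G$-invariant.

Now replace each $\mu_h$ by its product with the uniform measure on two points. We obtain a nonatomic Bernoulli action of $G$, with a four point base space, that is conservative and not ergodic.
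\end{example}

\end{document}
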